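# Beurling's quasianalyticity theorem in sharp form, with criteria for Volberg's theorem and Bernstein's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how large the sublevel sets of a function with a prescribed rate of polynomial approximation can be. This answers a question of Borichev, Nazarov and Sodin. We also solve the one-sided problem, in which only the negative frequencies are restricted. Both answers are given by explicit scalar recursions and require nothing of the rate except monotonicity. As consequences, we obtain a necessary and sufficient condition for Volberg's theorem on the logarithmic integral, and an explicit solution of Bernstein's weighted approximation problem for even monotone weights.

## 1. Introduction

Throughout, $\omega:[0,\infty)\to[0,\infty)$ is continuous, nondecreasing and unbounded. The condition
$$\sum_{n\ge1}\frac{\omega(n)}{n^2}=\infty \tag{B}$$
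appears in three classical problems.

### Previous results

**Beurling's theorem.** Let $E_n(f)$ be the distance from $f\in C[-1,1]$ to the polynomials of degree at most $n$. Put
$$\mathcal B_\omega=\{f:E_n(f)=O(e^{-\omega(n)})\},\qquad m_f(t)=|\{x\in[-1,1]:|f(x)|\le t\}|.$$
Beurling [1] proved that (B) holds if and only if $m_f(0)=0$ for all nonzero $f\in\mathcal B_\omega$.

Bounds for $m_f$ were found by Nazarov, Sodin and Volberg [8] for Denjoy–Carleman classes (see [10] for several variables). Borichev, Nazarov and Sodin [2] treated exponential approximation along a lacunary sequence of degrees. In [2, §6.1] they ask for a proof of Beurling's theorem by constructive function theory, and for a sharp quantitative form of it.

**Volberg's theorem.** Volberg [11] (see also [12]) proved that, under (B) and regularity assumptions on $\omega$, a nonzero function on the circle with $\hat f(-n)=O(e^{-\omega(n)})$ has an integrable logarithm. Brennan [4] showed that it suffices to assume that $\omega(n)/\sqrt n$ increases. Regularity cannot simply be dropped; see Borichev and Volberg [3, §7] and Koosis [6, Addendum]. To my knowledge, no necessary and sufficient condition was known.

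**Bernstein's problem.** Suppose $\omega(t)/\log t\to\infty$ and let $W(x)=e^{\omega(|x|)}$. Let $C_W$ be the space of continuous $g$ on $\mathbb R$ with $g/W\to0$ at infinity, normed by $\sup|g|/W$. The problem is to decide when polynomials are dense in $C_W$.

Condition (B) is necessary (Hall). It is sufficient when $\omega$ is convex in $\log t$ (Izumi–Kawata, Carleson [5]), but not in general [6, VI.H.3]. The general criteria of Akhiezer, Mergelyan, Pollard, de Branges and Poltoratski involve extremal polynomials, or the existence of auxiliary entire functions or sequences; see [7, 9].

### The recursions

For $k\ge0$ set
$$N_k=\min\{n\in\mathbb Z_{\ge1}:\omega(n)\ge2^k\},\qquad y_k=\frac{2^k}{N_k},\qquad \kappa_k=\frac{4^k}{N_k}.$$
Then $y_{k+1}\le2y_k$. Since $1/N_k\asymp\sum_{n\ge N_k}n^{-2}$, condition (B) is equivalent to $\sum y_k=\infty$.

Given a positive sequence $(r_k)_{k\ge k_0}$, call an index $k$ **active** if $r_k\ge2y_k$. The sequence is an **orbit** if $k_0$ is active and it obeys the following rules.

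- If $k$ is active, then $r_{k+1}=r_k-y_k$.
- If $k$ is not active, a **one-sided orbit** has $r_{k+1}=r_k/2$.
- If $k$ is not active, a **two-sided orbit** has $r_{k+1}=2^{-2^{k-l}}r_k$, where $l$ is the last active index before $k$.

### New results

**Theorem A (sharp form of Beurling's theorem).**

(a) For every nonzero $f\in\mathcal B_\omega$ there is a two-sided orbit with $m_f(e^{-2^k})\le r_k$ for all large $k$.

(b) Assume (B). For every two-sided orbit there is a nonzero $f\in\mathcal B_\omega$ with $m_f(e^{-2^k})\ge r_k$ for all large $k$.

Part (a) is effective. If all $y_k\le1$, $E_n(f)\le e^{-\omega(n)}$ and $e^{-2^j}\le\|f\|\le1$, the proof gives the bound for all $k\ge j+3$, with an orbit whose initial value $r_{j+3}$ is an absolute constant.

On the circle $\mathbb T$, with normalized measure, put
$$\mathcal A_\omega=\{f\in L^\infty:\operatorname{dist}(f,z^{-n}H^\infty)=O(e^{-\omega(n)})\},\qquad L_f(a)=\int_{\mathbb T}\min\Big(\log^+\frac1{|f|},\,a\Big).$$

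**Theorem B (one-sided version).**

(a) For every nonzero $f\in\mathcal A_\omega$ there is a one-sided orbit with $L_f(2^k)\le2^kr_k$ for all large $k$.

(b) Assume (B). For every one-sided orbit there is a nonzero continuous $f\in\mathcal A_\omega$ with $L_f(2^k)\ge2^kr_k$ for all large $k$.

**Theorem C (criterion for Volberg's theorem).** The following are equivalent.

1. Every nonzero $f\in L^1(\mathbb T)$ with $\hat f(-n)=O(e^{-\omega(n)})$ as $n\to+\infty$ has $\log|f|\in L^1$.
2. The same holds for continuous $f$.
3. For every $K_0>0$, the following sequence is bounded:
$$K_{k+1}=K_k+\Big(K_k-\frac{4^k}{N_k}\Big)^+.$$

**Theorem D (Bernstein's problem for even monotone weights).** Suppose $\omega(t)/\log t\to\infty$. The following are equivalent.

1. Polynomials are dense in $C_W$.
2. Every positive measure $\sigma$ on $\mathbb R$ with $\int W\,d\sigma<\infty$ is determined by its moments.
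3. Every nonzero $f\in\mathcal B_\omega$ satisfies $m_f(t)=O(t^c)$ for some $c=c(f)>0$.
4. Every two-sided orbit has only finitely many active indices.

Section 7 gives a weight that satisfies both criteria but has no minorant covered by Brennan's or Carleson's theorem.

The idea of spreading smallness from one level to the next comes from [2]. The interpolation in Lemma 4 follows Nadirashvili and [8, (4.1)]. Almost analytic extensions, used in Lemma 5, go back to Dyn'kin and Volberg. The main new tool is Lemma 5, a spreading lemma modulo $H^\infty$.

## 2. Orbits

Orbits can be defined for any positive sequence $(y_k)$. They satisfy
$$\min(y_k,r_k/2)\le r_k-r_{k+1}\le2y_k. \tag{2.1}$$
Hence every orbit tends to $0$ when $\sum y_k=\infty$.

For a one-sided orbit, $2^kr_k$ is nondecreasing. For a two-sided orbit,
$$\begin{aligned}
r_k&\ge2^{-2^{k-l}}r_l&&\text{if $l\le k$ is active},\\
r_k&\le4\cdot2^{-2^{k-l}}r_l&&\text{if $l$ is the last active index before $k$}.
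\end{aligned}\tag{2.2}$$
So a two-sided orbit with finitely many active indices has $r_k=O(e^{-c2^k})$ for some $c>0$. One with infinitely many has $\log r_k=o(2^k)$.

**Lemma 1.** Let $r,r'$ be orbits of the same type for sequences $y,y'$. Suppose that $k_1$ is active for $r'$, that $r_{k_1}\le r'_{k_1}$, and that $y'_k\le y_k$ at every $k\ge k_1$ active for $r$. Then, for $k\ge k_1$, we have $r_k\le r'_k$, and $k$ is active for $r'$ whenever it is active for $r$.

*Proof.* Use induction. If $k$ is active for $r$, it is active for $r'$, and $r_k-y_k\le r'_k-y'_k$. If it is active only for $r'$, then $r_{k+1}\le r_k/2\le r'_{k+1}$. If it is active for neither, the last active index of $r'$ is at least that of $r$, so $r'_{k+1}/r'_k\ge r_{k+1}/r_k$. ∎

We record three reductions.

- In Theorems C and D it suffices to consider orbits starting at $k_0=0$ with $r_0$ large.
- The conditions C(3) and D(4) are unchanged when $\omega$ is replaced by $\omega/2$. Indeed, $(r_k)$ is an orbit for $\omega/2$ exactly when $(2r_{k-1})$ is one for $\omega$. For C(3), note that $K_k=2^{k-1}r_k$ turns the one-sided recursion into the one stated there.
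- In proving upper bounds we may assume $y_k\le1$. Replacing $N_k$ by $\max(N_k,2^k)$ replaces $y_k$ by $\bar y_k=\min(y_k,1)$. Either $\bar y_k=y_k$ eventually, or all orbits for $\bar y$ tend to $0$. In both cases $\bar y_k=y_k$ at all large active indices of such an orbit, so Lemma 1 bounds it eventually by an orbit for $y$.

Both upper bounds use the next lemma.

**Lemma 2.** Let $y_k\le1$ and $0\le m_k\le B$. Suppose that, for some integer $Q\ge1$ and some $c\in(0,1]$,
$$m_{k-Q}\ge m_k+c\min(m_k,y_k)\qquad(k\ge j_0+Q). \tag{2.3}$$
Put $C_0=2^{Q+1}/c$ and let $0<\varepsilon<1/C_0$. Let $r$ be an orbit for the sequence $(\varepsilon y_{k+Q})$, starting at $j_0$ with $r_{j_0}\ge B+2$. Then
$$r_j-r_i\le\varepsilon2^{i-j+1}y_{j+Q}\le\varepsilon2^{i-j+Q+1}y_j\qquad(i\ge j). \tag{2.4}$$
If $k\ge j_0$ is the first index with $m_k>r_k$, then
$$r_k\le C_0\varepsilon y_k. \tag{2.5}$$

*Proof.* Inequality (2.4) follows from (2.1) and $y_{k+1}\le2y_k$. It gives $r_{j_0+Q}\ge B$, so $k>j_0+Q$. Hence
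$$r_k+c\min(r_k,y_k)<m_{k-Q}\le r_{k-Q}\le r_k+\varepsilon2^{Q+1}y_k,$$
which implies (2.5). ∎

The sequence $r'_k=r_{k-Q}/\varepsilon$ is an orbit for $y$, and $r'_k\ge r_k$. So in each application it is enough to show that the index $k$ in Lemma 2 does not exist when $\varepsilon$ is small.

## 3. The two-sided upper bound

**Proposition 3.** Let $f:\mathbb R\to\mathbb C$ satisfy $\|f\|_\infty\le1$. Suppose that for each $k$ there is an entire function $g_k$ of exponential type at most $N_k$ with $\|f-g_k\|_\infty\le e^{-2^k}$. Let $J$ be a compact interval on which $f\not\equiv0$, and put
$$m_k=|\{x\in J:|f(x)|\le e^{-2^k}\}|.$$
Then some two-sided orbit satisfies $m_k\le r_k$ for all large $k$.

Theorem A(a) follows by applying this to a small multiple of $f(\cos x)$ on $[0,\pi]$, since cosine does not increase length.

Assume $y_k\le1$ and put $c_1=1/500$.

**Lemma 4.** Let $j<k$. Let $I$ be a compact interval with $\max_I|f|\ge e^{-2^j}$ and
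$$|I|\le c_1y_i\,2^{2^{i-j}/8}\qquad(j<i\le k).$$
Then $E=\{x\in I:|f(x)|\le e^{-2^k}\}$ has measure at most $60e^{-2^{k-j}}|I|$.

*Proof.* Put $D=2^j$. Write $g_k=\sum_{i=j+1}^kh_i$, where $h_{j+1}=g_{j+1}$ and $h_i=g_i-g_{i-1}$ for $i>j+1$. With $u=2^{i-j}$,
$$\|h_i\|_\infty\le2e^{D-uD/2},\qquad N_i|I|\le c_1uDe^{u/8}.$$
Bernstein's inequality $\|h_i^{(D)}\|_\infty\le N_i^D\|h_i\|_\infty$ and $D!\ge(D/e)^D$ give
$$\frac{|I|^D}{D!}\|g_k^{(D)}\|_\infty\le2\sum_{u=2,4,8,\dots}(e^2c_1ue^{-3u/8})^D\le2(3e^2c_1)^D\le\frac{e^{-D}}4. \tag{3.1}$$

Suppose $|E|>0$. Choose $D$ points of $E$ whose consecutive distances are at least $|E|/D$, and let $\Pi$ be the Lagrange interpolant of $g_k$ at these points. Since $|g_k|\le2e^{-2^k}$ on $E$,
$$\max_I|\Pi|\le2e^{-2^k}\Big(\frac{D|I|}{|E|}\Big)^{D-1}\sum_{t=1}^D\frac1{(t-1)!(D-t)!}\le e^{-2^k}\Big(\frac{2e|I|}{|E|}\Big)^D.$$
The interpolation error on $I$ is at most the left side of (3.1), while $\max_I|g_k|\ge e^{-D}/2$. Hence $\max_I|\Pi|\ge e^{-D}/4$. Taking $D$-th roots gives the claim, since $8e^2<60$. ∎

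*Proof of Proposition 3.* Choose $j_0$ with $\max_J|f|\ge e^{-2^{j_0}}$. For $j\ge j_0$, every component of $\{x\in J:|f|<e^{-2^j}\}$ has an endpoint where $|f|=e^{-2^j}$. Summing Lemma 4 over the components gives
$$m_j\le c_1y_i2^{2^{i-j}/8}\ \text{ for all }j<i\le k\quad\Longrightarrow\quad m_k\le60e^{-2^{k-j}}m_j. \tag{3.2}$$

Next take $j=k-3$ and $\ell=c_1y_k/4$. If every component has length at most $\ell$, Lemma 4 gives $m_j\ge2m_k$. Otherwise apply it to an interval of length $\ell$ in the closure of a long component, adjacent to an endpoint as above. This gives $m_j\ge m_k+\ell/2$. So (2.3) holds with $Q=3$ and $c=c_1/8$.

Take the two-sided orbit of Lemma 2, with $B=|J|$ and $\varepsilon$ a sufficiently small absolute constant. Suppose $k$ is the first index with $m_k>r_k$. Let $j\le k$ be the last index with $r_j>c_1y_j/2$; the index $j_0$ has this property.

By (2.4), $r_{j+3}\ge r_j/2\ge c_1y_j/4$. Hence $j+3$ is active for $r$. Also $k>j+3$, since otherwise $r_k\ge c_1y_k/32$, contrary to (2.5). By (2.2),
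$$r_i\ge\tfrac12r_j\,2^{-2^{i-j}/8}\qquad(i\ge j).$$
Since $m_j\le r_j$, and $r_i\le c_1y_i/2$ for $j<i\le k$, the hypothesis of (3.2) holds. Therefore
$$m_k\le60e^{-2^{k-j}}r_j\le\tfrac12r_j\,2^{-2^{k-j}/8}\le r_k,$$
a contradiction. ∎

## 4. The one-sided upper bound

The modulus of an $H^\infty$ function is almost arbitrary, so smallness of $f$ does not spread along $\mathbb T$. We show that it spreads after an analytic correction.

In this section $|I|$ is normalized length, $\mu_I$ is the mean of $\mu$ on $I$, and $P\mu$ is the Poisson integral. We write $d=1-|z|$, and $C$ denotes absolute constants.

For an arc $I$, let $D_I$ be the disc of radius $\pi|I|$ about its midpoint. Dilations of arcs and discs are concentric. For $\mu\ge0$,
$$P\mu(z)\ge\frac{d}{160|I|}\,\mu_I\qquad(z\in3D_I\cap\mathbb D). \tag{4.1}$$

If $f\in H^\infty$, then $\log|f|\in L^1$ and Theorem B(a) is immediate. Otherwise, after multiplying $f$ by a small constant, we may assume
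$$\|f\|_\infty\le1,\qquad \|f-g_k\|_\infty\le e^{-2^k},\qquad g_k\in z^{-N_k}H^\infty,\qquad y_k\le1.$$
Choose $j_0$ so that $|\hat f(-n)|>4e^{-2^{j_0}}$ for some $n\ge1$.

Call a measurable function $\mu$ on $\mathbb T$ **$k$-admissible** if $0\le\mu\le2^k$ and
$$|f-h|\le(1+2^{-k})e^{-\mu}\quad\text{a.e., for some }h\in H^\infty.$$
Let $M_k$ be the supremum of $\int\mu$ over such functions, and let $m_k=2^{-k}M_k\le1$. Taking $h=0$ shows that $L_f(2^k)\le2^km_k$.

When working with a given $\mu$, we subtract its $h$ from $f$ and from every $g_i$. This preserves admissibility, the approximation errors and the negative Fourier coefficients. Then $|g_k|\le3e^{-\mu}$ on $\mathbb T$, so
$$|g_k(z)|\le3\exp(2N_kd-P\mu(z))\qquad(0<d\le1/2). \tag{4.2}$$

**Lemma 5 (spreading modulo $H^\infty$).** There is an absolute constant $A=2^q\ge2^{12}$ with the following property. Let $j+q\le p\le k$, and put $b=2^j$ and $\ell=b/N_p$. Let $\mu$ be $k$-admissible, with $K=\int\mu$. Assume that either $p=k$ or
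$$1\le K\le\kappa_i/A\qquad(p\le i\le k). \tag{4.3}$$

(a) Let $U$ be a finite union of arcs $I$ with $|I|\le\ell$ and $\mu_I=Ab$, such that the arcs $4I$ are disjoint. Then the function $\nu$, equal to $b$ on $U$ and to $\min(\mu/2,b)$ elsewhere, is $j$-admissible.

(b) If $\mu_I\le Ab$ for every arc of length $\ell$, then $M_j\ge K/(50A)$.

*Proof.* Note that $\ell\le1/A$. The constants $C$ below do not depend on $A$.

*Step 1: an almost analytic extension.* If $p=k$, put $F=g_k$. Otherwise put $t_i=8K2^{-i}$. Fix a smooth function $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
$$F=g_p+\sum_{i=p}^{k-1}\eta(d/t_i)(g_{i+1}-g_i).$$
Then $F=g_k$ near $\mathbb T$. By (4.3),
$$2^{-i}\le t_i\le8/A,\qquad 4N_{i+1}t_i=128\cdot2^iK/\kappa_{i+1}\le2^i/4.$$
On the annulus $t_i\le d\le2t_i$ we therefore have
$$|g_{i+1}-g_i|\le2e^{-2^i+2N_{i+1}d}\le2e^{-\frac34 2^i},\qquad P\mu\le\frac{2K}d\le\frac{2^i}4.$$
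In particular,
$$|\bar\partial F|\le C\sum_{i=p}^{k-1}t_i^{-1}e^{-\frac34 2^i}\mathbf 1_{[t_i,2t_i]}(d). \tag{4.4}$$

Let $\Omega$ be the outer function with modulus $e^\mu$. The function $G=z^{N_p}F\Omega$ is smooth and bounded in $\mathbb D$. It satisfies $|\bar\partial G|\le C$, and its boundary values have modulus at most $3$. Subtracting the Cauchy transform of $\bar\partial G$ and applying the maximum principle gives $|G|\le C$. Thus, using (4.2) when $p=k$, in both cases
$$|F|\le C\exp(2N_pd-P\mu)\qquad(0<d\le1/2). \tag{4.5}$$

*Step 2: a cutoff.* The radial projection of $3D_I$ lies in $4I$, so each radius meets at most one of the discs $3D_I$. Choose a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on each $2D_I$ and supported in $\bigcup3D_I$, with $|\nabla\chi|\le C/|I|$ on $3D_I$. Let $V$ be the outer function with modulus $e^\nu$.

Let $z\in3D_I\cap\mathbb D$ be a point where $\nabla\chi\ne0$. It lies outside all the discs $2D_{I'}$, so its Poisson kernel varies by a factor of at most $9$ on each arc $I'$ of the family. Hence $P\mu\ge\frac{Ab}9P\mathbf 1_U$ at $z$, and
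$$P\nu\le\tfrac12P\mu+bP\mathbf 1_U\le\tfrac34P\mu.$$
By (4.1), (4.5) and $N_p\le b/|I|$,
$$|FV|\le C\exp\Big(\frac{2bd}{|I|}-\frac{Abd}{640|I|}\Big)\le C\exp\Big(-\frac{Abd}{1000|I|}\Big).$$

So the integral of $|FV\bar\partial\chi|$ along any radius is at most $C/(Ab)$. The same holds for $|V\bar\partial F|$, by (4.4) together with $|V|\le e^b$ and $2^p\ge Ab$.

*Step 3: duality.* Let $\phi$ be an analytic polynomial with $\|\phi\|_{L^1(\mathbb T)}\le1$. By the Hardy–Littlewood theorem, its radial maximal function has $L^1$ norm at most $C$. Green's formula and Step 2 give
$$\Big|\frac1{2\pi i}\int_{\mathbb T}\chi g_kV\phi\,dz\Big|\le\frac1\pi\iint_{\mathbb D}|\phi V\,\bar\partial(\chi F)|\le\frac C{Ab}.$$
On $\mathbb T$ we have $|(1-\chi)fV|\le1+2^{-k}$, since $\nu\le\mu$ off $U$. Also $|\chi(f-g_k)V|\le e^{b-2^k}$. As $2^k\ge Ab$,
$$\Big|\frac1{2\pi i}\int_{\mathbb T}fV\phi\,dz\Big|\le1+\frac C{Ab}\le1+\frac1b,$$
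once $A$ is large enough.

By the Hahn–Banach theorem there is $w$ with $\|w\|_\infty\le1+1/b$ and $fV-w\in H^\infty$. Then $h=(fV-w)/V$ belongs to $H^\infty$, and $|f-h|\le(1+2^{-j})e^{-\nu}$. This proves (a).

*Step 4: proof of (b).* Let $E=\{\mu>Ab\}$. If $\int_E\mu\le K/2$, the $j$-admissible function $\min(\mu,b)$ has integral at least $K/(2A)$.

Otherwise choose a compact set $E'\subset E$ of Lebesgue points with $\int_{E'}\mu>K/2$. About each point of $E'$ take the longest centred open arc $I$ with $|I|\le\ell$ and $\mu_I\ge Ab$. Then $\mu_I=Ab$. Moreover $\mu_{12I}\le2Ab$: use maximality if $12|I|\le\ell$, and a covering by arcs of length $\ell$ otherwise.

Compactness and the Vitali lemma give a finite subfamily for which the arcs $4I$ are disjoint and the arcs $12I$ cover $E'$. Its union $U$ satisfies $K/2\le24Ab|U|$. By (a), $M_j\ge b|U|\ge K/(48A)$. ∎

**Lemma 6.** (a) Inequality (2.3) holds with $Q=q+7$ and $c=2^{-Q-1}$.

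(b) Suppose $k\ge j+q$, $A\le X\le M_k$, and $X\le\kappa_i$ for $j<i\le k$. Then $M_j\ge X/(50A^2)$.

*Proof.* (a) Take $j=k-Q\ge j_0$ and $p=k$, so that $\ell=2^{-Q}y_k$. Let $\mu$ be $k$-admissible with integral $K$.

Suppose $\mu_I\ge Ab$ for every arc of length $\ell$. Then (4.1) and (4.2) give $|g_k|\le3e^{-b}$ on the circle $d=\ell$. Cauchy's estimates give $|\hat f(-n)|\le4e^{-b}$ for all $n\ge1$, contrary to the choice of $j_0$. By continuity, two cases remain.

If every arc of length $\ell$ has $\mu_I<Ab$, then Lemma 5(b) gives $m_j\ge2\cdot2^{-k}K$.

If some such arc has $\mu_I=Ab$, apply Lemma 5(a) to this arc alone. We have $\nu\ge2^{-Q}\mu$ everywhere, and $\int_I(\nu-2^{-Q}\mu)=(1-2^{-7})b\ell$. Hence $m_j\ge2^{-k}K+\ell/2$.

Taking the supremum over $\mu$ proves (a).

(b) Scaling an admissible function down, choose a $k$-admissible $\mu$ with $K=X/A$. Take $p=j+q$. Then (4.3) holds and $K\le\kappa_p/A=Ab\ell$. So Lemma 5(b) applies. ∎

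*Proof of Theorem B(a).* Take the one-sided orbit of Lemma 2, with $r_{j_0}=A$ and $\varepsilon$ a sufficiently small absolute constant. Suppose $k$ is the first index with $m_k>r_k$.

Put $X=2^kr_k<M_k$. Since $2^ir_i$ is nondecreasing, $X\ge\max(A,\kappa_{j_0})$. Let $j\le k$ be the last index with $\kappa_j\le X$. By (2.5),
$$X\le C_0\varepsilon\kappa_k\le C_0\varepsilon4^{k-j}X.$$
For small $\varepsilon$ this forces $k\ge j+s$, where $2^s=128A^2$. Now (2.4) and Lemma 6(b) give
$$2^jr_j\le2^jr_{j+s}+\varepsilon2^{s+Q+1}\kappa_j\le(2^{-s}+\varepsilon2^{s+Q+1})X<\frac X{50A^2}\le M_j.$$
Thus $m_j>r_j$, contradicting the choice of $k$. ∎

## 5. Extremal functions

Identify $\mathbb T$ with $[-\pi,\pi]$ through $z=e^{ix}$.

**Proposition 7.** There is an absolute constant $L\ge2\pi$ with the following property. Let $r$ be an orbit with infinitely many active indices and with $r_\infty:=\lim r_k<1/(4L)$. Then there are a nonzero $f\in C(\mathbb T)$ and functions $f_k\in C(\mathbb T)$ such that, for large $k$,
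$$\|f-f_{k+1}\|_\infty\le2e^{-2\omega(n)}\qquad(N_k\le n<N_{k+1}), \tag{5.1}$$
and the following holds.

- If $r$ is two-sided, $f_{k+1}$ is an even trigonometric polynomial of degree at most $N_k/2$, and $|f|\le e^{-2^k}$ on $[-Lr_k,Lr_k]$.
- If $r$ is one-sided, $f_{k+1}$ has spectrum in $[-N_k/2,\infty)$, and the same bound on $f$ holds whenever $k$ is active.

*Proof.* Start the orbit at an active index $k_0\ge1$ with $4Lr_{k_0}\le1$. Put
$$\delta_k=\sum_{i\ge k}2^{-(i-k)/2}(r_i-r_{i+1}),\qquad s_k=L\Big(r_\infty+\sum_{i\ge k}\delta_i\Big),\qquad I_k=[-s_k,s_k].$$
Then $Lr_k\le s_k\le4Lr_k\le1$.

We use the standard binomial polynomials
$$B_R(w)=\sum_{t=R}^{2R-1}\binom{2R-1}{t}w^t(1-w)^{2R-1-t}.$$
They map $[0,1]$ into itself and satisfy $B_R(w)+B_R(1-w)=1$. Estimating term by term gives
$$|B_R(w)|\le|8w|^R,\qquad|1-B_R(w)|\le|8(1-w)|^R\qquad(|w|\le1). \tag{5.2}$$

*Factors at active indices.* For active $l$ there is an even trigonometric polynomial $\psi_l$ of degree at most $C/(L\delta_l)$, with $0\le\psi_l\le1$, such that
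$$\psi_l(x)\le\frac{|x|}{400s_l}\ \text{ on }I_{l+1},\qquad \psi_l\ge1-\frac1{400}\ \text{ off }I_l.$$
To obtain it, multiply two polynomials with values in $[0,1]$. The first is
$$1-\Big(\frac{\sin(nx/2)}{n\sin(x/2)}\Big)^2,\qquad n=\lceil100/s_l\rceil,$$
which is at most $101|x|/s_l$ everywhere and at least $1-1/800$ off $I_l$. The second is a Jackson approximation, with error at most $10^{-5}$, to the piecewise linear function equal to $0$ on $I_{l+1}$ and to $1$ off $I_l$.

Put $\Phi_l=B_{R_l}(\psi_l)$ with $R_l=2^{l+15}$. Then $0\le\Phi_l\le1$, and
$$1-\Phi_l\le e^{-R_l}\ \text{ off }I_l,\qquad \Phi_l\le\Big(\frac{r_k}{4r_l}\Big)^{R_l}\ \text{ on }I_k\quad(k>l). \tag{5.3}$$

If $l\le k$ are both active, then $\delta_l\ge2^{-(k-l)/2}y_k$, and so
$$\deg\Phi_l\le CL^{-1}2^{-(k-l)/2}N_k,$$
with $C$ independent of $L$. Fix $L$ so large that these degrees, summed over active $l\le k$, are at most $N_k/2$. Since $N_k$ is nondecreasing, this bound holds for inactive $k$ as well.

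Set $f_{k_0}=e^{-2^{k_0+1}}$ and $f_{k+1}=f_k\Phi_k$, where $\Phi_k=1$ for inactive $k$ unless specified below. We prove by induction that
$$\|f_{k+1}-f_k\|_\infty\le e^{-2^{k+1}}, \tag{5.4}$$
$$|f_k|\le e^{-2^{k+1}}\ \text{ on }I_k. \tag{5.5}$$
In the one-sided case (5.5) is claimed only for active $k$. Inequality (5.4) keeps $\|f_k\|_\infty\le1$. At an active index, (5.4) follows from (5.5) on $I_k$ and from (5.3) off $I_k$.

*The two-sided case.* Let $l$ be the last active index before $k$. By (2.2) and (5.3), $|f_k|\le\Phi_l\le2^{-2^{k+15}}$ on $I_k$. This proves (5.5).

*The one-sided case.* Let $l<k$ be consecutive active indices, and put $R=2^{l+13}$. By (5.3), $|f_{l+1}|\le e^{-4R}$ on $I_{l+1}$. If $k-l\le12$, this already gives (5.5) at $k$.

Otherwise insert the analytic factor
$$\Phi_{l+1}=B_R(\psi),\qquad\psi(z)=\Big(\frac{1-z}{1+es_k-z}\Big)^\theta,\qquad\theta=2^{k-l-12}.$$
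It creates no lower frequencies. We have $|\psi|\le1$ on $\mathbb T$ and $|\psi|\le e^{-\theta}$ on $I_k$. Since $s_k/s_{l+1}\le8\cdot2^{l-k}$,
$$|1-\psi|\le\frac{\theta es_k}{|1-z|}\le4\pi e\,2^{-12}<\frac1{100}\qquad\text{off }I_{l+1}.$$

By (5.2), $|f_{l+2}-f_{l+1}|$ is at most $e^{-R}$ off $I_{l+1}$, and at most $e^{-4R}16^R\le e^{-R}$ on it. This gives (5.4) at $l+1$. On $I_k$,
$$|f_k|=|f_{l+2}|\le e^{-4R}8^Re^{-\theta R}\le e^{-2^{k+1}},$$
which is (5.5).

*The limit.* By (5.4), $f_k\to f$ uniformly and $\|f-f_k\|_\infty\le2e^{-2^{k+1}}$. This gives (5.1), because $\omega(n)<2^{k+1}$ for positive integers $n<N_{k+1}$. With (5.5) it gives $|f|\le e^{-2^k}$ on $I_k$. Finally, $|1-\Phi_k|\le e^{-2^k}$ at $x=\pi$ for every $k$, so $f\ne0$ there. ∎

*Proof of Theorem A(b).* If there are finitely many active indices, then $r_k=O(e^{-c2^k})$, and $x^D$ works for large $D$.

Otherwise Proposition 7 applies, since $r_k\to0$. Put $F(x)=f(2\arcsin x)$. The function $f_{k+1}(2\arcsin x)$ is an algebraic polynomial of degree at most $N_k$, so $F\in\mathcal B_\omega$ by (5.1). For large $k$,
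$$m_F(e^{-2^k})\ge2\sin(Lr_k/2)\ge r_k.\qquad∎$$

*Proof of Theorem B(b).* If there are finitely many active indices, then $2^kr_k$ is bounded, and a small constant function works.

Otherwise take $f$ from Proposition 7. If $l\le k$ is the last active index, then for large $k$
$$L_f(2^k)\ge2^lLr_l/\pi\ge2^{l+1}r_l\ge2^kr_k.\qquad∎$$

## 6. Proofs of the criteria

Condition C(3) says that $2^kr_k$ is bounded for every one-sided orbit.

Whenever C(3) or D(4) fails, the failure is shown by an orbit to which Proposition 7 applies. If (B) holds, this is because all orbits tend to $0$. If (B) fails, take $r_k=1/(8L)+\sum_{i\ge k}y_i$ for large $k$; all its indices are active.

*Proof of Theorem C.* The implication (1)⇒(2) is trivial.

(2)⇒(3). Suppose (3) fails, and take $f$ from Proposition 7. By (5.1), $|\hat f(-n)|\le2e^{-2\omega(n)}$ for large $n$. Also $\int\log^+(1/|f|)\ge2^kr_k$ for all large active $k$, and these numbers are unbounded. So (2) fails.

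(3)⇒(1). First, $\kappa_k\to\infty$: if $\kappa_k\le X$ infinitely often, the sequence with $K_0=2X$ is unbounded. For $N_k\le n<N_{k+1}$,
$$\omega(n)\ge2^k\ge\tfrac12\sqrt{\kappa_{k+1}n}.$$
Hence $\omega(n)/\sqrt n\to\infty$, and $\sum_{t>n}e^{-\omega(t)}=O(e^{-\omega(n)/2})$.

Given $f$ as in (1), put $f_-=\sum_{n\ge1}\hat f(-n)z^{-n}$, so that $f-f_-\in H^1$. Let $\Psi$ be the outer function with modulus $1/(1+|f-f_-|)$. Then $\Psi(f-f_-)\in H^\infty$, so $\Psi f$ is a nonzero element of $\mathcal A_{\omega/2}$.

The weight $\omega/2$ also satisfies (3). Theorem B(a) therefore gives $\log|\Psi f|\in L^1$, and hence $\log|f|\in L^1$. ∎

*Proof of Theorem D.* By duality, (1) fails exactly when some nonzero real measure $\sigma$ with $\int W\,d|\sigma|\le1$ annihilates the polynomials.

(4)⇒(3) follows from Theorem A(a) and (2.2).

(4)⇒(1). Suppose such a measure $\sigma$ exists, and put
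$$f(x)=\int e^{ixt}\,d\sigma(t),\qquad g_k(x)=\int_{|t|\le N_k}e^{ixt}\,d\sigma(t).$$
Proposition 3 applies on a large interval centred at $0$ and gives $m_k=O(e^{-c2^k})$ for some $c>0$. But all derivatives of $f$ vanish at $0$, so $m_k\ge c_De^{-2^k/D}$ for every $D$. This is a contradiction.

(4)⇒(2). The weight $\omega/4$ satisfies (4), so polynomials are dense in $C_{W^{1/4}}$. Since $(1+x^2)W^{1/2}=O(W)$, they are dense in $L^2((1+x^2)\,d\sigma)$. By M. Riesz's theorem, this density is equivalent to determinacy of $\sigma$.

(2)⇒(1). The positive and negative parts of an annihilating measure would be distinct measures with the same moments.

Finally, suppose (4) fails, and take $f$ from Proposition 7. Since $|f|\le e^{-2^k}$ on $[-r_k,r_k]$ and $\log r_k=o(2^k)$, we have $f(x)=O(|x|^D)$ at $0$ for every $D$. Thus $f(2\arcsin x)$ violates (3).

By (5.1), $|\hat f(n)|\le2e^{-2\omega(|n|)}$ for large $|n|$. So $\sigma=\sum\hat f(n)\delta_n$ is a nonzero measure with $\int W\,d|\sigma|<\infty$. It annihilates the polynomials because all derivatives of $f$ vanish at $0$. Hence (1) fails too. ∎

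## 7. Examples

**Brennan's condition.** Suppose (B) holds and $\omega(n)/\sqrt n$ is nondecreasing. From $\omega(N_i-1)<2^i$ (for $N_i>1$) and $2^k\le\omega(N_k)$ we get $\kappa_i\ge\kappa_k/2$ for $i\ge k$. By (2.1), every one-sided orbit has an index with $r_k\le y_k$, that is, $K_k\le\kappa_k/2$. From there on $K_k$ is constant. So Theorem C contains Brennan's theorem.

**A weight beyond the classical conditions.** Put $\tau_j=2^{-8^j}$. Form $(y_k)$ from blocks $j=1,2,\dots$, each consisting of three runs:

1. doubling from $\tau_j$ up to $2^j$;
2. doubling from $\tau_j$ up to $2^{-j}$;
3. halving from $2^{-j-1}$ down to $2\tau_{j+1}$.

The numbers $N_k=2^k/y_k$ are nondecreasing integers. They come from the weight $\omega(n)=\max(\{0\}\cup\{2^k:N_k\le n\})$, interpolated linearly.

Every orbit enters all late blocks with $r\le1$, and it is at least halved whenever $y\ge1$. So $r_k\le y_k$ at the end $k$ of the second run. At that index $\kappa_k=\min_{i\ge k}\kappa_i$, so no later index is active. Thus both C(3) and D(4) hold.

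On the other hand, let $\mathsf M_n=\sup_{t>0}t^ne^{-\omega(t)}$. Testing at $t=N_i-1$ gives
$$\sum_{2^k\le n<2^{k+1}}\mathsf M_n^{-1/n}\le2y_ie^{2^{i-k}}\qquad(i\ge k).$$
For the last $2j$ indices of the first run, let $i$ be the start of the second run. For all other indices take $i=k$. Block $j$ then contributes $O(j\tau_je^{4^j}+2^{-j})$, so Carleman's series $\sum\mathsf M_n^{-1/n}$ converges.

By the classical equivalence of Carleman's and Ostrowski's conditions, no minorant of $\omega$ that is convex in $\log t$ satisfies (B). Nor does any minorant $\omega_1$ with $\omega_1(t)/\sqrt t$ increasing, because $\frac12\int_1^t\omega_1(u)\,du/u$ would then be a minorant of the previous kind.

**Lacunary approximation.** Suppose $E_{n_j}(f)\le e^{-n_j}$ with $n_{j+1}/n_j\to\infty$. The corollary in [2] gives $j^{-1}\log\log(1/m_f(e^{-n_j}))\to\infty$.

Here $y_k$ doubles from about $n_j/n_{j+1}$ to about $1$ as $2^k$ runs from $n_j$ to $n_{j+1}$. A two-sided orbit that enters this range with a small value $\rho\gg n_j/n_{j+1}$ stays active until $y_k\asymp\rho$. By (2.2), it leaves with a value $\rho'$ satisfying $\log(1/\rho')\asymp1/\rho$. For very lacunary sequences, the sharp lower bound for $1/m_f(e^{-n_j})$ is therefore a tower of exponentials that gains one level with each $j$.

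## References

1. A. Beurling, *Collected Works*, Vol. I, Birkhäuser, 1989, pp. 396–403.
2. A. Borichev, F. Nazarov, M. Sodin, *Lower bounds for quasianalytic functions, II. The Bernstein quasianalytic functions*, arXiv:math/0301217.
3. A. Borichev, A. Volberg, *Uniqueness theorems for almost analytic functions*, Algebra i Analiz 1 (1989), no. 1.
4. J. Brennan, *Functions with rapidly decreasing negative Fourier coefficients*, in Lecture Notes in Math. 1275, Springer, 1987.
5. L. Carleson, *On Bernstein's approximation problem*, Proc. Amer. Math. Soc. 2 (1951), 953–961.
6. P. Koosis, *The Logarithmic Integral I*, Cambridge University Press, 1988.
7. D. Lubinsky, *A survey of weighted polynomial approximation with exponential weights*, Surveys in Approximation Theory 3 (2007); arXiv:math/0701099.
8. F. Nazarov, M. Sodin, A. Volberg, *Lower bounds for quasianalytic functions, I. How to control smooth functions?*, arXiv:math/0208233.
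9. A. Poltoratski, *Bernstein's problem on weighted polynomial approximation*, arXiv:1110.2540.
10. A. Rainer, *Effective quasianalytic Remez inequalities on tame sets*, arXiv:2606.08183.
11. A. Volberg, *The logarithm of an almost analytic function is summable*, Dokl. Akad. Nauk SSSR 265 (1982), 1297–1302.
12. A. Volberg, B. Jöricke, *Summability of the logarithm of an almost analytic function and a generalization of the Levinson–Cartwright theorem*, Math. USSR-Sb. 58 (1987), 337–349.
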